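\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Gin}{\Gamma_{\rm in}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Classical solutions to nonlinear kinetic Fokker--Planck equations]{Global classical solutions to nonlinear kinetic Fokker--Planck equations in bounded domains under large inflow data}
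\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large-data global regularity for the nonlinear kinetic Fokker--Planck equation that conserves mass, momentum and energy, with bounded collision frequency, in a bounded domain of any dimension with Maxwellian-type inflow. Every bounded initial datum of finite energy, with or without vacuum, generates a global solution which is classical for positive times. Its density, bulk velocity and temperature obey pointwise bounds up to the boundary. The solution is renormalized and satisfies the energy and entropy balances as identities. For H\"older continuous, exponentially decaying data without vacuum we also prove uniqueness. The proof couples exponential moments, generated by the escape of fast particles, with a barrier carried by the incoming particles, and closes by a Gr\"onwall argument along a moving front.
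\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether a gas governed by the nonlinear kinetic Fokker--Planck equation, and fed through the boundary of a bounded domain $\Omega\subset\R^d$, can form a vacuum, overheat, or lose regularity. We construct solutions for which none of this happens, however large the data are.

For a distribution function $f(t,x,v)\ge0$, the density, bulk velocity, temperature and mean square speed are given by
\[
\rho_f=\int_{\R^d} f\dd v,\qquad \rho_fu_f=\int_{\R^d} vf\dd v,\qquad d\rho_f\cT_f=\int_{\R^d}|v-u_f|^2f\dd v,\qquad \fe_f=|u_f|^2+d\cT_f,
\]
with $u_f=0$ and $\cT_f=0$ where $\rho_f=0$. Writing $Y=\partial_t+v\cdot\nabla_x$, we consider
\begin{equation}\label{main}
\begin{cases}
Yf=\nu_f\nabla_v\cdot\big(\cT_f\nabla_vf+(v-u_f)f\big)\quad\text{in }(0,\infty)\times\Omega\times\R^d,\\
f|_{t=0}=f^0,\qquad \gamma f|_{\Sigma_-}=g,
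\end{cases}
\end{equation}
where $\Sigma_-$ is the incoming boundary and $\nu_f=\nu(\rho_f,u_f,\cT_f)$. Degeneracy of the macroscopic state is measured by
\[
\Xi=\rho+\rho^{-1}+|u|+\cT+\cT^{-1}\in[4,\infty].
\]
We assume that, for some $\nu_*,N>0$ and $\kappa\in(0,1/2]$,
\begin{equation}\label{nu}
\nu\text{ is locally Lipschitz on }\{\Xi<\infty\},\qquad \kappa\,\Xi^{-N}\le\nu\le\nu_*.
\end{equation}
Examples are $\nu=1$, $\nu=\rho/(1+\rho)$, and $\nu=\min\{\nu_*,\rho^p\cT^q\}$ for any real $p,q$.

The operator in \eqref{main}, known in plasma physics as the Dougherty operator \cite{D}, has the conservation laws and the $H$-theorem of the Landau operator. For $\nu=1$ on the torus, weak solutions were constructed in \cite{CG,CHY}. Choi and Song \cite{CS} then obtained weak solutions in bounded domains, for bounded $\nu$, from data of finite mass, energy and entropy. They left open whether these solutions are renormalized, and noted that the existing theory does not give uniqueness. Stronger conclusions are available in perturbative regimes: near a Maxwellian \cite{LY}, and near a homogeneous state with specular reflection \cite{Song}.

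Large regular solutions are known for related equations whose structure controls the coefficients. This control comes from a maximum principle in \cite{IM,AZ}, from spatial averaging in \cite{Sh}, and from the exclusion principle in \cite{GH}. For the BGK model, Duhamel's formula bounds the density from below \cite{PP}. For the Landau and Boltzmann equations, regularity is conditional on hydrodynamic bounds \cite{HS,IS}, and lower bounds on the density follow from assumed upper bounds \cite{HST}.

In \eqref{main}, $u_f$ and $\cT_f$ are quotients by $\rho_f$. They can be large where the gas is rarefied, and a large drift can rarefy the gas further. The upper and lower bounds thus depend on each other. We know of no earlier work establishing them for large solutions of this boundary value problem.

\medskip
\noindent\textbf{Informal principle.} Let $L$ denote the size of $\sqrt{\fe_f}$ and $K$ that of $\log(1/\rho_f)$. Fast particles leave $\Omega$, and this produces exponential tails, so that $L\lesssim K$. A particle entering with speed $V$ has Maxwellian weight $e^{-CV^2}$, and stopping it takes work of order $V^2$. Hence $K\lesssim\int L\dd x_1$ along its path. Together the two estimates are exactly linear. Global suprema therefore give no information, but Gr\"onwall's lemma applies \emph{in space}. Proposition~\ref{key} is the rigorous version.

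\subsection{Main results}

Throughout, $d\ge1$ and $\Omega\subset B_R$ is open with $C^2$ boundary and outward normal $n$. We put $\cO=\Omega\times\R^d$, $\cO_t=(0,t)\times\cO$ and $\Sigma^t=[0,t]\times\partial\Omega\times\R^d$. We denote by $\Sigma_\pm$ the part of $[0,\infty)\times\partial\Omega\times\R^d$ where $\pm n\cdot v>0$, and set $\Gin=(\{0\}\times\overline\cO)\cup\Sigma_-$. The inflow is measurable and satisfies, for some unit vector $e$,
\begin{equation}\label{g}
0\le g\le\kappa^{-1}e^{-\kappa\jp v},\qquad g\ge\kappa e^{-|v|^2/\kappa}\quad\text{whenever }\Big|\frac v{|v|}-e\Big|\le\kappa .
\end{equation}
Since $\kappa$ may be decreased, this covers every Maxwellian reservoir with bounded $\Xi$, with arbitrary dependence on $(t,x)$. Outside a cone of velocities, $g$ may vanish.

\begin{theorem}\label{thm1}
Assume \eqref{nu} and \eqref{g}. Let $0\le f^0\in L^\infty(\cO)$ with $\int_\cO\jp v^2f^0<\infty$. Then \eqref{main} has a global solution $(f,\gamma f)$ with the following properties.
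\begin{enumerate}[(I)]
\item $f\in C([0,\infty);L^1(\cO,\jp v^2\dd x\dd v))$, $f(0)=f^0$, and
\begin{equation}\label{max}
0\le f\le e^{d\nu_*t}\max\{\|f^0\|_\infty,\|g\|_\infty\}.
\end{equation}
\item For each $t_0>0$ there are $C,c>0$ such that, for all $t\ge t_0$ and $(x,v)\in\cO$,
\begin{equation}\label{hydro}
|u_f|+\sqrt{\cT_f}+|\log\rho_f|+|\log\cT_f|\le C(1+t),\qquad f\le e^{C(1+t)-c|v|}.
\end{equation}
\item $f$, $Yf$, $\nabla_vf$ and $\nabla_v^2f$ are continuous in $(0,\infty)\times\cO$, and the equation holds pointwise.
\item The solution is renormalized. Put $a=\nu_f\cT_f$ and $b=\nu_f(v-u_f)$. For every $t>0$ we have $a|\nabla_v\sqrt f|^2\in L^1(\cO_t)$, and
\begin{multline}\label{ren}
\Big[\int_\cO\beta(f)\varphi\Big]_0^t+\int_{\Sigma^t}\beta(\gamma f)\varphi\,(n\cdot v)
=\int_{\cO_t}\Big(\beta(f)(Y\varphi-b\cdot\nabla_v\varphi)\\
+(\nabla_v\cdot b)\big(f\beta'(f)-\beta(f)\big)\varphi-a\nabla_v\beta(f)\cdot\nabla_v\varphi-a\beta''(f)|\nabla_vf|^2\varphi\Big)
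\end{multline}
for all $\beta\in C^2(\R)$ with $\beta(0)=0$ and all $\varphi\in C_c^1([0,t]\times\overline\cO)$.
\item For every $t>0$ and $\phi\in\{1,v_i,|v|^2\}$,
\begin{gather*}
\Big[\int_\cO\phi f\Big]_0^t+\int_{\Sigma^t}\phi\,\gamma f\,(n\cdot v)=0,\\
\Big[\int_\cO f\log f\Big]_0^t+\int_{\Sigma^t}\gamma f\log\gamma f\,(n\cdot v)+\int_{\cO_t}\frac{\nu_f}{\cT_ff}\big|\cT_f\nabla_vf+(v-u_f)f\big|^2=0 .
\end{gather*}
\end{enumerate}
\end{theorem}

Our second theorem gives well-posedness. A \emph{regular solution} on $(0,T)$ is a nonnegative weak solution, in the sense of Section~\ref{s:lin}, for which $\Xi_f$ is bounded on $(0,T)\times\Omega$.

\begin{theorem}\label{thm2}
Assume \eqref{nu} and \eqref{g}. Let $0\le f^0\le Ce^{-\kappa\jp v}$ with $\rho_{f^0}>0$ on $\overline\Omega$. Suppose that $f^0$ and $g$ together define a H\"older continuous function on $\Gin$. Then, for every $T>0$, \eqref{main} has exactly one regular solution on $(0,T)$. It is H\"older continuous on $\overline{\cO_T}$ and satisfies (I)--(V).
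\end{theorem}

\begin{remark}
We comment on the scope of the theorems.
\begin{enumerate}
\item Theorem~\ref{thm1} requires no smallness, convexity, positivity of $f^0$, or moment beyond the energy. In particular $f^0=0$ is allowed. Theorem~\ref{thm2} includes all H\"older local Maxwellians with bounded $\Xi$ that are compatible with $g$.
\item Even for linear equations, solutions of the inflow problem are in general only H\"older continuous at the grazing set \cite{Z,KW}.
\item Under \eqref{nu} and \eqref{g}, Theorem~\ref{thm1} gives renormalized solutions for all bounded initial data of the class considered in \cite{CS}. It does not assert that \emph{every} weak solution is renormalized. Unbounded data, unbounded $\nu$, reflecting walls, bounds uniform in time, and uniqueness from a vacuum are not covered.
\end{enumerate}
\end{remark}

\subsection{Strategy of proof}\leavevmode

\smallskip
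\noindent\textbf{Step 1: Exponential moments.} We test the equation with an exponential of $\jp v-x\cdot v/(2R)$. Transport then produces a damping of order $|v|^2$. After integration in $v$, this absorbs the unbounded temperature. The weight is an exponential counterpart of the moment-gain multipliers of Lions and Perthame \cite{LP}.

\smallskip
\noindent\textbf{Step 2: Pointwise tails.} The ellipticity ratio is at most exponential in $K$, and the constant in Moser's iteration is polynomial in that ratio. Step 1 thus gives $f\le e^{CK-c|v|}$ locally, and hence $L\lesssim K$.

\smallskip
\noindent\textbf{Step 3: A barrier.} A subsolution supported on fast incoming velocities gives $K\lesssim1+\int L+L^{4/5}$ behind a moving front. Barriers are used to spread positivity in \cite{HST}. Here the dependence on the size of the coefficients has to be at most linear.

\smallskip
\noindent\textbf{Step 4: Closing the estimate.} Step 2 uses information slightly ahead of the front. A weighted supremum absorbs this shift. The resulting bounds make a truncation of the coefficients inactive at positive times.

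\smallskip
\noindent\textbf{Step 5: Uniqueness.} The difference estimate contains a coefficient that is singular at the wall. We control it by a Hardy-type inequality for velocity averages.

\subsection{Organization of the paper}
Section~\ref{s:key} contains the a priori estimate. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{s:ex} and~\ref{s:un}. Appendix~\ref{app} adapts the known local regularity theory to the form we need.

\section{Hydrodynamic bounds from the inflow boundary}\label{s:key}

\subsection{The linear problem}\label{s:lin}
Measurable functions $(a,\mu,w)$ of $(t,x)$ are called \emph{admissible} if they are bounded, $\inf a>0$, and $0\le\mu\le\nu_*$. With $b=\mu(v-w)$, consider
\begin{equation}\label{lin}
Yf=\cL f:=a\Delta_vf+\nabla_v\cdot(bf)\ \text{ in }\cO_T,\qquad f|_{t=0}=f^0,\qquad\gamma f|_{\Sigma_-}=g .
\end{equation}
A \emph{weak solution} is a pair $(f,\gamma f)$, bounded by $Ce^{-c|v|}$ for some $C,c>0$, such that $f\in C([0,T];L^2(\cO))$, $\nabla_vf\in L^2(\cO_T)$, and \eqref{ren} holds with $\beta(z)=z$. For \eqref{main} the coefficients are $(a,\mu,w)=(\nu_f\cT_f,\nu_f,u_f)$.

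We use two results of Zhu on the equation
\[
Yf=\nabla_v\cdot(a\nabla_vf+G_1)+B\cdot\nabla_vf+c_0f+G_0,
\]
where $a,a^{-1},B,c_0$ are bounded and measurable. First, if $G_0=G_1=0$ and the data are bounded with every polynomial weight, the inflow problem has a unique weak solution, which is also bounded with every polynomial weight \cite[Theorem 1.1]{Z}. Second, if $G_0,G_1\in L^2$, every weak solution satisfies the chain rule up to the boundary for $\beta\in C^{1,1}$ \cite[Lemma 2.5]{Z}. After a cutoff in $v$, the second result applies to locally bounded drifts and locally square-integrable sources. In particular, weak solutions of \eqref{lin} satisfy \eqref{ren}.

\begin{lemma}\label{l:lin}
Let $(a,\mu,w)$ be admissible, and let $0\le f^0,g\le C_0e^{-\kappa'\jp v}$ with $\kappa'>0$.
\begin{enumerate}[(i)]
\item Problem \eqref{lin} has a unique weak solution. It satisfies \eqref{max}, $\jp v^k\nabla_vf\in L^2(\cO_T)$ for all $k$, and $f\le C_0e^{C_1t-\kappa'\jp v}$. Here $C_1$ depends only on $d,\nu_*,\kappa',\|a\|_\infty,\|w\|_\infty$.
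\item Let $\Phi\ge0$ be Lipschitz and compactly supported in $v$, with $\nabla_v^2\Phi$ bounded. If $Y\Phi\le\cL\Phi$, and $\Phi$ lies below the data on $\Gin$, then $\Phi\le f$.
\item Suppose that the coefficients converge a.e.\ and the initial data converge in $L^2$, with all the bounds above uniform. Then the solutions converge in $C([0,T];L^2(\cO))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cL f=a\Delta_vf+b\cdot\nabla_vf+d\mu f$ and replace $b$ by $b_j=\mu(\min\{1,j/|v|\}v-w)$. Zhu's theorem gives solutions $f_j$. Since $\nabla_v\cdot b_j$ is uniformly bounded, the chain rule for $z_+^2$ and Gr\"onwall's lemma give the comparison principle, for the solutions and their traces. The zero function is a solution. The two claimed upper bounds are supersolutions, because $v\cdot\nabla_ve^{-\kappa'\jp v}\le0$. Testing with $\jp v^{2k}f_j$ then bounds $\jp v^k\nabla_vf_j$ in $L^2$.

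The difference $f_j-f_l$ solves the $j$-th equation with source $(b_j-b_l)\cdot\nabla_vf_l$, which tends to zero in $L^2$. By the energy estimate, the solutions, their velocity gradients and their traces are Cauchy. This gives existence. The same comparison argument gives uniqueness and (ii).

For (iii), let $f$ solve the limiting problem. The difference from the $j$-th solution solves the $j$-th equation with source $\nabla_v\cdot((a^j-a)\nabla_vf+(b^j-b)f)$. The field under the divergence tends to zero in $L^2$ by dominated convergence, and the energy estimate concludes.
\end{proof}

We now tie the coefficients to the solution by requiring
\begin{equation}\label{S}
\kappa\,\Xi_f^{-N-1}\le a\le1+\nu_*\fe_f,\qquad |w|^2\le\fe_f .
\end{equation}
Regular solutions of \eqref{main} satisfy \eqref{S}, and so do the approximations of Section~\ref{s:ex}.

\begin{proposition}\label{key}
Let $0<t_0<T\le1$. Let $f$ solve \eqref{lin} with admissible coefficients satisfying \eqref{S}, with $g$ as in \eqref{g}, and with $0\le f^0\le C_0e^{-\kappa\jp v}$. Put
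\[
\cM=2+\|f\|_{L^\infty(\cO_T)}+\sup_{t\le T}\int_\cO\jp v^2f(t).
\]
Then, almost everywhere for $t\ge t_0$,
\[
\sqrt{\fe_f}+\log\Xi_f\le C\log\cM,\qquad f\le\cM^Ce^{-c|v|}.
\]
The constants $C,c>0$ depend only on $d,\Omega,R,\kappa,N,\nu_*,t_0$. They do not depend on $C_0$ or on the bounds in the definition of admissibility.
\end{proposition}

Until the end of its proof, constants have this dependence, $e=e_1$, and we drop the subscript $f$.

\subsection{Exponential moments}

\begin{lemma}\label{l:mom}
There is $\lambda>0$ such that $\int_\cO e^{\lambda t|v|/2}f(t)\le C\cM$ for all $t\le T$.
\end{lemma}

\begin{proof}
For $A\ge1$ and $\lambda\le\kappa/2$, set
\[
\jp v_A=(A^2+|v|^2)^{1/2},\qquad\psi=\jp v_A-\frac{x\cdot v}{2R},\qquad\Psi=e^{\lambda t\psi}.
\]
Then $\frac12\jp v_A\le\psi\le\frac32\jp v_A$, $|\nabla_v\psi|\le\frac32$ and $\Delta_v\psi\le d/A$. By Lemma~\ref{l:lin}, $f$ decays fast enough for $\Psi$ to be a test function.

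Fix $(t,x)$. If $\jp{v_*}_A\ge3\jp v_A$, then $\Psi(v_*)\ge\Psi(v)$. Hence, for all $v$ and $v_*$,
\[
|v_*|^2\Psi(v)\le9\jp v_A^2\Psi(v)+\jp{v_*}_A^2\Psi(v_*).
\]
Integrating against $f(v)f(v_*)$ and dividing by $\rho$ gives
\begin{equation}\label{assoc}
\fe\int_{\R^d}\Psi f\dd v\le10\int_{\R^d}\jp v_A^2\Psi f\dd v.
\end{equation}

Let $\ve=1/(44R)$. Choose $A$ and $\lambda$ so that $\nu_*(\frac94\lambda+\frac dA)\le\ve/2$. By \eqref{S} and Young's inequality,
\[
a\Delta_v\Psi-b\cdot\nabla_v\Psi
\le\lambda t\Big[(1+\nu_*\fe)\Big(\frac94\lambda+\frac dA\Big)+\frac32\nu_*(|v|+\sqrt\fe)\Big]\Psi
\le\lambda t\big[\ve(\fe+|v|^2)+C\big]\Psi .
\]
Moreover $Y\Psi=(\lambda\psi-\lambda t|v|^2/(2R))\Psi$. Using \eqref{assoc}, we obtain
\[
\int_{\R^d}f\,(Y\Psi+a\Delta_v\Psi-b\cdot\nabla_v\Psi)\dd v\le\int_{\R^d}\Big(C\jp v_A-\frac{\lambda t}{4R}\jp v_A^2\Big)\Psi f\dd v .
\]
Where the last bracket is positive we have $\lambda t\jp v_A\le C$, and so $\Psi\le C$. The right-hand side is therefore at most $C\int\jp vf\dd v$. Finally, $\Psi=1$ at $t=0$, the outgoing flux is nonnegative, and the incoming flux is bounded by \eqref{g}. Green's formula gives $\int_\cO\Psi f(t)\le C\cM$.
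\end{proof}

\subsection{A barrier behind a moving front}
Define
\[
c_*=\frac{4R+2}{t_0},\qquad\sigma(t,x)=x_1+R-c_*\Big(t-\frac{t_0}2\Big),\qquad
\cD_s=\{(t,x)\in(0,T)\times\Omega:\sigma<s\}.
\]
We use these sets for $s_0\le s\le0$, where $s_0=-c_*$. They increase with $s$, and
\begin{equation}\label{geo}
\cD_{s_0}=\emptyset,\qquad[t_0,T)\times\Omega\subset\cD_{-1},\qquad\cD_0\subset\{t>t_0/2\}.
\end{equation}

\begin{lemma}\label{l:bar}
Let $\ell:[s_0,0]\to[1,\infty)$ be nondecreasing, with $\sqrt a+|w|\le\ell(s)$ a.e.\ in $\cD_s$ for every $s$. Then, for every $s_*\in(s_0,0]$,
\[
\log\frac1\rho\le C\Big(1+\int_{s_0}^{s_*}\ell+\ell(s_*)^{4/5}\Big)\quad\text{a.e.\ in }\cD_{s_*}.
\]
\end{lemma}

\begin{proof}
Write $\ell_*=\ell(s_*)$, and define $V\ge1$ by $V^2=C_2(1+\int_{s_0}^{s_*}\ell+\ell_*^{4/5})$. Set
\[
q(s)=\frac{4\nu_*(2V+\ell(s))}V,\qquad W(s)=\frac{\kappa V}2-\int_{s_0}^sq .
\]
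We fix $C_2\ge1$ so large that $V\ge4c_*$ and $W\ge\kappa V/4$ on $[s_0,s_*]$. In the ball $|v-Ve_1|\le\kappa V/2$ we then have
\[
|v|\le2V,\qquad Y\sigma=v_1-c_*\ge V/2,\qquad\big|v/|v|-e_1\big|\le\kappa.
\]
Let $\zeta:\R\to[0,1]$ be Lipschitz and nonincreasing, with $\zeta=0$ on $[s_*,\infty)$. For $B>0$ to be chosen, put
\[
\Phi=\kappa\,e^{-4V^2/\kappa-B(\sigma-s_0)}\zeta(\sigma)\,h(y),\qquad h(y)=(1-|y|^2)_+^2,\qquad y=\frac{v-Ve_1}{W(\sigma)} .
\]
Then $\Phi\le g$ on $\Sigma_-$, and $\Phi=0$ at $t=0$.

We check that $\Phi$ is a subsolution. A monotone function has countably many jumps, so $\sqrt a+|w|\le\ell(\sigma)$ a.e.\ in $\cD_0$. On the support of $\Phi$, this gives $|b|\le qV/4$. Since $y\cdot\nabla h=-|y||\nabla h|$,
\[
(Y-b\cdot\nabla_v)[h(y)]\le\frac{qV}{4W}(1-2|y|)|\nabla h|\le C\Big(1+\frac{\ell_*}V\Big)h .
\]
Indeed, the middle expression is nonpositive for $|y|\ge1/2$, and $|\nabla h|\le Ch$ for $|y|\le1/2$. In the unit ball, $\Delta h=8-(8+4d)(1-|y|^2)\ge-Ch$. Hence $-a\Delta_v[h(y)]\le C\ell_*^2V^{-2}h$. The terms coming from $\zeta'$ and from $d\mu\Phi$ have the favorable sign. Altogether,
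\[
Y\Phi-\cL\Phi\le\Big(-\frac{BV}2+C\Big(1+\frac{\ell_*^2}{V^2}\Big)\Big)\Phi .
\]
Since $\ell_*^2\le V^5$, this is nonpositive if $B$ is a large constant multiple of $V^2$.

Lemma~\ref{l:lin}(ii) gives $f\ge\Phi$. Integrating in $v$ yields $\rho\ge e^{-CV^2}\zeta(\sigma)$. It remains to let $\zeta$ increase to the indicator of $(-\infty,s_*)$.
\end{proof}

\subsection{Control of the temperature by the density}
Introduce the nondecreasing functions
\[
L(s)=2+\esssup_{\cD_s}\sqrt\fe,\qquad K(s)=\esssup_{\cD_s}\log_+\frac1\rho,
\]
where the supremum over the empty set is zero. Both are finite. Indeed, Lemma~\ref{l:bar} with a constant $\ell$ gives $K(0)<\infty$, and the decay of $f$ then gives $L(0)<\infty$. By \eqref{S}, we may now take $\ell=CL$ in that lemma:
\begin{equation}\label{KL}
K(s)\le C\Big(1+\int_{s_0}^sL+L(s)^{4/5}\Big).
\end{equation}
The next lemma goes in the opposite direction.

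\begin{lemma}\label{l:LK}
Let $0<\eta\le1$ and $s_0\le s\le-\eta$. Put
\[
P=\log\cM+\log\frac1\eta+K(s+\eta)+\log L(s+\eta).
\]
Then $\Xi\le e^{CP}$ and $f\le e^{CP-c|v|}$ a.e.\ for $(t,x)\in\cD_s$. Moreover $L(s)\le CP$.
\end{lemma}

\begin{proof}
At least half of the mass at $(t,x)$ lies in $\{|v-u|^2\le2d\cT\}$, so $\rho\le C\cM\cT^{d/2}$. This bounds $\rho$ in terms of $\fe$, and $\cT^{-1}$ in terms of $\rho^{-1}$. Thus $\Xi\le e^{CP}$ in $\cD_{s+\eta}$. By \eqref{S}, also $a+a^{-1}+|w|\le e^{CP}$ there.

Take $\bar z=(\bar t,\bar x,\bar v)\in\cD_s\times\R^d$ and $r=c\eta/\jp{\bar v}$. For small $c$, the kinetic cylinder $Q=Q_r(\bar z)$ defined in \eqref{cyl} lies in $\{t>0,\ \sigma<s+\eta\}$. On $Q\cap\Sigma_-$ we have $g\le k:=Ce^{-\kappa|\bar v|}$. As explained in Appendix~\ref{app}, the function $h=(e^{-d\nu_*t}f-k)_+$, extended by zero, is then a subsolution in $Q$. By Lemma~\ref{l:mom} and \eqref{geo},
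\[
\|h\|_{L^2(Q)}^2\le\cM\int_{Q\cap\cO_T}f\le C\cM^2e^{-\lambda t_0|\bar v|/4}.
\]
Lemma~\ref{l:moser}, with $\Lambda=e^{CP}\jp{\bar v}$, gives
\[
f\le Ck+e^{CP}\jp{\bar v}^Ce^{-\lambda t_0|\bar v|/8}\quad\text{a.e.\ in }Q_{r/2}(\bar z)\cap\cO_T.
\]
Countably many such cylinders cover $\cD_s\times\R^d$, which proves the bound on $f$.

Finally, let $V$ be a large constant multiple of $P$. In $\cD_s$ we have
\[
\int_{|v|>V}|v|^2f\dd v\le Ce^{CP-cV/2}\le e^{-K(s)}\le\rho.
\]
Hence $\fe\le V^2+1$.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}
Combining \eqref{KL} with Lemma~\ref{l:LK}, we obtain
\begin{equation}\label{gron}
L(s)\le C_3\Big(\log\cM+\log\frac1\eta+\int_{s_0}^{s+\eta}L+L(s+\eta)^{4/5}\Big).
\end{equation}
We may assume $C_3\ge1$. Let $\Gamma=24C_3$, and define
\[
\omega(s)=|s|e^{-\Gamma(s-s_0)},\qquad X=\sup_{s_0\le s<0}\omega(s)L(s)<\infty .
\]
Given $s$, choose $\eta=\min\{|s|/2,1/\Gamma\}$. For $s'\le s+\eta$ we have $|s'|\ge|s|/2$, and so $\omega(s)L(s')\le2Xe^{\Gamma(s'-s)}$. It follows that
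\[
\omega(s)L(s+\eta)\le6X,\qquad\omega(s)\int_{s_0}^{s+\eta}L\le\frac{6X}\Gamma .
\]
Also $L^{4/5}\le L/\Gamma+\Gamma^4$ and $\omega(s)\log(1/\eta)\le C$. Multiplying \eqref{gron} by $\omega(s)$ and taking the supremum gives
\[
X\le\frac{12C_3}\Gamma X+C\log\cM=\frac X2+C\log\cM .
\]
Thus $L(-1/2)\le C\log\cM$, and \eqref{KL} gives the same bound for $K(-1/2)$. Lemma~\ref{l:LK} with $s=-1$ and $\eta=1/2$, together with \eqref{geo}, completes the proof.\qed

\begin{remark}\label{r:long}
Suppose the hypotheses of Proposition~\ref{key} hold on an interval $(0,T)$ of any length. By \eqref{S},
\[
a\Delta_v\jp v^2-b\cdot\nabla_v\jp v^2\le C(1+\fe),\qquad(a+|b|)f\le C(\jp v^2+\fe)f .
\]
The first inequality and Gr\"onwall's lemma yield
\begin{equation}\label{en}
\int_\cO\jp v^2f(t)\le e^{Ct}\Big(\int_\cO\jp v^2f^0+Ct\Big).
\end{equation}
With \eqref{max}, this gives $\log\cM\le C(1+t)$ up to time $t$. Applying the proposition on time windows of length at most one, we obtain \eqref{hydro} a.e.\ on $[t_0,T)$. The constants are independent of $T$. They depend on $f^0$ only through $\|f^0\|_\infty$ and $\int\jp v^2f^0$.
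\end{remark}

\section{The inflow problem}\label{s:ex}

\subsection{The regularized system}
Fix a continuous $\chi:[0,\infty]\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. For $\ve>0$ write $\chi_\ve=\chi(\ve\Xi_f)$, and set
\begin{equation}\label{trunc}
a=\chi_\ve\nu_f\cT_f+1-\chi_\ve,\qquad\mu=\chi_\ve\nu_f,\qquad w=\chi_\ve u_f .
\end{equation}
These are continuous functions of the moments $\int(1,v,|v|^2)f\dd v$. They are admissible, with bounds independent of $f$, and they satisfy \eqref{S} by \eqref{nu}. Where $\Xi_f\le1/\ve$, they are the coefficients of \eqref{main}.

\begin{lemma}\label{l:fix}
If $0\le f^0\le C_0e^{-\kappa\jp v}$, then \eqref{lin} with the coefficients \eqref{trunc} has a weak solution on $(0,T)$ for every $T>0$.
\end{lemma}

\begin{proof}
Let $\mathcal K=\{h:0\le h\le C'e^{-\kappa\jp v}\}$, a closed convex subset of $L^1(\cO_T)$. Map $h\in\mathcal K$ to the solution of \eqref{lin} whose coefficients are computed from $h$. By Lemma~\ref{l:lin}(i), this maps $\mathcal K$ into itself for a suitable $C'$. The map is continuous by Lemma~\ref{l:lin}(iii). Its image is relatively compact by the interior estimate of Lemma~\ref{l:hol}. Schauder's fixed point theorem applies.
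\end{proof}

\subsection{Passing to the limit}
Let $f^0$ be as in Theorem~\ref{thm1}. Let $f_\ve$ be given by Lemma~\ref{l:fix}, with $T=1/\ve$ and datum $f^0\mathbf 1_{|v|\le1/\ve}$. By Remark~\ref{r:long}, $f_\ve$ satisfies \eqref{max}, \eqref{en} and \eqref{hydro} uniformly in $\ve$. Given $0<t_0<T_1$, the truncation is therefore inactive on $(t_0,T_1)$ for small $\ve$, and the coefficients are uniformly admissible there.

By Lemma~\ref{l:hol}, a subsequence converges locally uniformly in $(0,\infty)\times\cO$ to a function $f$. The tail bound in \eqref{hydro} gives pointwise convergence of the moments, and convergence of $f_\ve(t_0)$ in $L^2$. Thus $f$ satisfies \eqref{max} and (II). By Lemma~\ref{l:lin}(iii), it is a regular solution of \eqref{main} on every interval $(t_0,T_1)$. Lemma~\ref{l:hol} shows that its coefficients are locally H\"older continuous, and Lemma~\ref{l:grad} gives (III).

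We turn to the initial datum. By Remark~\ref{r:long}, $(a+|b|)f_\ve$ is bounded in $L^\infty(0,1;L^1(\cO))$. Hence $|\int(f(t)-f^0)\varphi|\le C_\varphi t$ for $\varphi\in C_c^\infty(\cO)$ and $t\le1$. Formula \eqref{ren} for $f_\ve$, with $\beta(z)=z^2$, gives in the limit
\[
\|f(t)\|_2^2\le e^{d\nu_*t}(\|f^0\|_2^2+Ct).
\]
So $f(t)\to f^0$ strongly in $L^2$ as $t\downarrow0$. By \eqref{en} and Scheff\'e's lemma, the convergence also holds in $L^1(\jp v^2)$. This proves (I).

\subsection{The energy and entropy identities}
On $(t_0,t)$, the decay of $f$ allows the test functions $1,v_i,|v|^2$. Their collision terms vanish by the definitions of $u_f$ and $\cT_f$.

Next, apply \eqref{ren} on $(t_0,t)$ with $\varphi=1$ and $\beta(z)=(z+\delta)\log(z+\delta)-\delta\log\delta$, and let $\delta\downarrow0$. Monotone convergence applies to the term containing $\beta''$, and dominated convergence to the others. We obtain
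\begin{equation}\label{ent}
\Big[\int_\cO f\log f\Big]_{t_0}^t+\int_{\Sigma^t\setminus\Sigma^{t_0}}\gamma f\log\gamma f\,(n\cdot v)+\int_{t_0}^t\!\!\int_\cO\big(4a|\nabla_v\sqrt f|^2-d\nu_ff\big)=0 .
\end{equation}
Expanding the square shows that the last integral equals the dissipation in (V).

Now let $t_0\downarrow0$. The mass and energy identities give $\jp v^2\gamma f\in L^1(\Sigma^t,|n\cdot v|)$. Both $f$ and $\gamma f$ are bounded, and $|z\log z|\le C(\jp v^2z+e^{-|v|^2/2})$ for bounded $z\ge0$. Hence the first two terms in \eqref{ent} converge. This gives $a|\nabla_v\sqrt f|^2\in L^1(\cO_t)$, and (V) follows.

Since $af\in L^1(\cO_t)$ and $f$ is bounded, $a|\nabla_vf|$ and $a|\nabla_vf|^2$ are integrable, as is $|b|f$. We may therefore let $t_0\downarrow0$ in \eqref{ren}. This proves (IV) and completes the proof of Theorem~\ref{thm1}.\qed

\section{Uniqueness and continuation}\label{s:un}

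Let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$, which is $C^2$ near the boundary. Write $\|h\|_k=\|\jp v^kh\|_{L^2(\cO)}$.

\begin{lemma}\label{l:uniq}
For the data of Theorem~\ref{thm2}, two regular solutions $f,\bar f$ on $(0,T)$ coincide.
\end{lemma}

\begin{proof}
\textit{Step 1: The difference estimate.} By Lemma~\ref{l:hol}, both solutions and their coefficients are H\"older continuous up to the boundary. Put $h=f-\bar f$ and $m=\int\jp v^2|h|\dd v$. Since $\Xi_f$ and $\Xi_{\bar f}$ are bounded, \eqref{nu} gives $|a-\bar a|+\jp v^{-1}|b-\bar b|\le Cm$. We have
\[
Yh=\nabla_v\cdot J,\qquad J=a\nabla_vh+bh+E,\qquad E=(a-\bar a)\nabla_v\bar f+(b-\bar b)\bar f,
\]
and $h=0$ on $\Gin$. Fix $k=d+5$. By Lemma~\ref{l:grad}, for some $\alpha\in(0,1)$,
\begin{equation}\label{E}
\int_{\R^d}\jp v^{2k}|E|^2\dd v\le Cm^2\big(t^{\alpha-1}+\delta^{\alpha-1}\big).
\end{equation}
For $t_1\le\min\{1,T\}$, define the finite quantities
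\[
\cE=\sup_{t\le t_1}\|h\|_k^2+\int_0^{t_1}\|\nabla_vh\|_k^2+\int_{\Sigma^{t_1}}\jp v^{2k}|\gamma h|^2|n\cdot v|,\qquad
\cI=\int_0^{t_1}\!\!\int_\Omega m^2\delta^{\alpha-1},
\]
and let $\cN=\cE+\cI$. Test the equation with $\jp v^{2k}h$ and integrate the drift term by parts. Since $\int_\Omega m^2\le C\|h\|_k^2$, \eqref{E} gives $\cE\le Ct_1^\alpha\cE+C\cI$. For small $t_1$ we conclude that
\begin{equation}\label{NI}
\cN\le C\cI,\qquad\int_0^{t_1}\|J\|_{k-1}^2\le C\cN .
\end{equation}

\textit{Step 2: A boundary layer estimate.} We claim that, for small $\eta$,
\begin{equation}\label{hardy}
\int_0^{t_1}\!\!\int_{\{\delta<\eta\}}m^2\le C\eta\log(1/\eta)\,\cN .
\end{equation}
We use a multiplier depending on $\delta$, in the spirit of \cite{CM}. The function $H=\jp v^{k-2}h$ solves $YH=\nabla_v\cdot J_1+J_0$. The functions $J_0$, $J_1$, $\nabla_vH$ and $\jp v^2H$ all have norm at most $C\sqrt\cN$ in $L^2(\cO_{t_1})$. Put
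\[
\lambda=\eta^{1/3},\qquad v_n=v\cdot\nabla\delta,\qquad\varsigma=\max\{-1,\min\{v_n/\lambda,1\}\},\qquad\varphi=(1-\delta/\eta)_+\,\varsigma .
\]
Let $S=\cO_{t_1}\cap\{\delta<\eta\}$ and $S'=S\cap\{|v_n|<\lambda\}$. Then
\[
Y\varphi=-\eta^{-1}v_n\varsigma\mathbf 1_S+O\big(\lambda^{-1}|v|^2\mathbf 1_{S'}\big),\qquad|\nabla_v\varphi|\le\lambda^{-1}\mathbf 1_{S'} .
\]
Set $Z=\int_Sv_n\varsigma H^2\ge0$ and $Z'=\int_{S'}H^2$. We apply the chain rule to $H^2$ with the test function $\varphi$. The terms at $t=t_1$ and on the boundary are bounded by $\cE$, so the Cauchy--Schwarz inequality gives
\[
Z/\eta\le C\cN+C\lambda^{-1}\sqrt{Z'\cN}.
\]
The one-dimensional Poincar\'e inequality in $v_n\in(-\lambda,2\lambda)$ gives $Z'\le CZ/\lambda+C\lambda^2\cN$. Since $\lambda^3=\eta$, this reads $\lambda^{-2}Z'\le CZ/\eta+C\cN$. Combining the two inequalities, we find
\[
\int_S(|v_n|+\lambda)H^2\le2Z+2\lambda Z'\le C\eta\,\cN .
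\]
Now \eqref{hardy} follows from the Cauchy--Schwarz inequality in $v$, because
\[
\int_{\R^d}\frac{\jp v^{8-2k}}{|v_n|+\lambda}\dd v\le C\log(1/\eta).
\]

\textit{Step 3: Conclusion.} Summing \eqref{hardy} over dyadic layers gives
\[
\cI\le C\eta^{\alpha/2}\cN+C\eta^{\alpha-1}t_1\cE .
\]
Choose first $\eta$ and then $t_1$ small. By \eqref{NI}, $\cN=0$, so $h=0$ on $[0,t_1]$. The same argument, with the same constants, applies on the subsequent intervals of length $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The function $\Xi_{f^0}$ is finite and continuous on $\overline\Omega$. Choose $\ve$ with $\Xi_{f^0}\le1/(2\ve)$. By Lemma~\ref{l:hol}, the solution of Lemma~\ref{l:fix} has moments that are continuous up to $t=0$. The truncation is thus inactive for a short time, and we obtain a local regular solution. By Lemma~\ref{l:uniq}, it extends uniquely to a maximal interval $[0,T^*)$.

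Suppose that $T^*<\infty$. By Remark~\ref{r:long}, $\Xi_f$ is bounded on $(T^*/2,T^*)\times\Omega$, so the coefficients are admissible on $(0,T^*)$. Lemmas~\ref{l:lin} and~\ref{l:hol} show that $f$ is H\"older continuous up to $t=T^*$ and bounded by $Ce^{-\kappa\jp v}$. Thus $f(T^*)$ and $g$ satisfy the hypotheses of the theorem, and the solution extends beyond $T^*$. This contradiction gives $T^*=\infty$.

Properties (I)--(V) follow as in Section~\ref{s:ex}.
\end{proof}

\appendix
\section{Local estimates for the linear problem}\label{app}

For $\bar z=(\bar t,\bar x,\bar v)$, let
\begin{equation}\label{cyl}
Q_r(\bar z)=\{\bar t-r^2<t\le\bar t,\ |x-\bar x-(t-\bar t)\bar v|<r^3,\ |v-\bar v|<r\},\qquad Q_r=Q_r(0).
\end{equation}
The map $(t,x,v)\mapsto(\bar t+r^2t,\bar x+r^3x+r^2t\bar v,\bar v+rv)$ sends $Q_1$ onto $Q_r(\bar z)$. It preserves the form of the equation and replaces $b$ by $rb$.

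A bounded function $h$ with $\nabla_vh\in L^2$ is a \emph{subsolution} if
\[
Y\beta(h)\le a\Delta_v\beta(h)+b\cdot\nabla_v\beta(h)
\]
in distributions for all convex nondecreasing $\beta\in C^2$.

Let $Q$ be a cylinder with $\bar t\le T$. Suppose that $\tilde f$ solves $Y\tilde f=a\Delta_v\tilde f+b\cdot\nabla_v\tilde f+G$ weakly in $\cO_T$, that $G\le0$ in $Q$, and that $\tilde f\le0$ on $Q\cap\Gin$. Then $\tilde f_+$, extended by zero, is a subsolution in $Q$, where we take $a=1$ and $b=0$ outside $\cO_T$. This follows from the chain rule, since the incoming and initial terms vanish and the outgoing term has a sign. We use this device as in \cite{Si,Z}.

The next lemma is the local boundedness estimate of \cite{PaPo,GIMV,GM}, with the dependence on the coefficients made explicit.

\begin{lemma}\label{l:moser}
Let $r\le1$, and let $h\ge0$ be a subsolution in $Q_r(\bar z)$, where $\Lambda^{-1}\le a\le\Lambda$ and $|b|\le\Lambda$. Then, with $C=C(d)$,
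\[
\|h\|_{L^\infty(Q_{r/2}(\bar z))}\le C(\Lambda/r)^C\|h\|_{L^2(Q_r(\bar z))}.
\]
\end{lemma}

\begin{proof}
By scaling, assume $r=1$ and $\bar z=0$. For $q\ge1$, the function $H=h^q$ is a subsolution. Let $\frac12\le r_1<r_2\le1$ and $\theta=r_2-r_1$. The energy inequality gives
\[
\|\nabla_vH\|_{L^2(Q_{r_1+\theta/2})}\le C\Lambda^2\theta^{-1}\|H\|_{L^2(Q_{r_2})}.
\]
For a cutoff $\phi$ between $Q_{r_1}$ and $Q_{r_1+\theta/2}$, we therefore have
\[
(Y-\Delta_v)(\phi H)\le\nabla_v\cdot F_1+F_0,\qquad\|F_0\|_2+\|F_1\|_2\le C\Lambda^3\theta^{-2}\|H\|_{L^2(Q_{r_2})}.
\]
For the constant-coefficient operator $Y-\Delta_v$, such an inequality implies $\|\phi H\|_p\le C(\|F_0\|_2+\|F_1\|_2)$ with $p=2+\frac1{2d}$ \cite[Lemma 10]{GM}. Iterate with $q=(p/2)^j$ and $\theta=2^{-j-2}$. The resulting constant is $\prod_{j\ge0}(C\Lambda^34^j)^{(2/p)^j}\le C\Lambda^C$.
\end{proof}

For bounded drifts, the following result is due to Silvestre \cite{Si} and Zhu \cite{Z}. We give the argument because our drift grows in $v$.

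\begin{lemma}\label{l:hol}
Let $f$ be the solution in Lemma~\ref{l:lin}, and suppose that the data are H\"older continuous on $\Gin$. There is $\alpha\in(0,1)$ such that, for all $k$, all $r\le1$, and all $z,\bar z\in\cO_T$ with $|z-\bar z|\le1$,
\[
\osc_{Q_r(\bar z)\cap\cO_T}f\le C_kr^\alpha\jp{\bar v}^{-k},\qquad|f(z)-f(\bar z)|\le C_k|z-\bar z|^\alpha\jp{\bar v}^{-k}.
\]
Without continuity of the data, these estimates hold locally in $(t,x)\in(0,T)\times\Omega$. The constants depend on the coefficients only through their admissibility bounds.
\end{lemma}

\begin{proof}
We use the following consequence of the weak Harnack inequality \cite[Theorem 5]{GM}. Let $Q^-=Q_{1/40}((-\tau_0,0,0))$ with $\tau_0=19/3200$. If a subsolution $0\le h\le1$ in $Q_1$ vanishes on a quarter of $Q^-$, then $h\le1-\vartheta$ in $Q_{1/40}$. Here $\vartheta>0$ depends only on $d$ and on bounds for $a,a^{-1},b$.

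Let $r\le c\jp{\bar v}^{-2}$, so that $r|b|\le C$ in $Q_r(\bar z)$. Let $\omega(r)$ be the oscillation over $Q_r(\bar z)$ of the function equal to $f$ in $\cO_T$ and to the data on $\Gin$. Fix a small $\theta>0$, and let $\alpha_0$ be the H\"older exponent of the data. We claim that
\begin{equation}\label{osc}
\omega(\theta r/40)\le(1-\vartheta/2)\,\omega(r)+Cr^{\alpha_0}.
\end{equation}

Suppose first that $Q_{\theta r}(\bar z)$ does not meet $\Gin$. Let $l$ be the midpoint of the range of $f$ there, and take $C\ge d\nu_*\|f\|_\infty$. The two functions $(\pm(f-l)-C(t-\bar t+r^2))_+$, extended by zero, are subsolutions in this cylinder. One of them vanishes on half of the rescaled $Q^-$, and \eqref{osc} follows.

Otherwise, pick $z'\in Q_{\theta r}(\bar z)\cap\Gin$, and let $l$ be the datum at $z'$. The functions
\[
\big(\pm(f-l)-Cr^{\alpha_0}-C(t-\bar t+r^2)\big)_+,
\]
extended by zero, are subsolutions in $Q_r(\bar z)$. To obtain \eqref{osc}, it suffices to show that a quarter of the rescaled $Q^-$ lies outside $\cO_T$. This is clear if $t'=0$ and $\theta^2<\tau_0$. If $z'\in\Sigma_-$, write the positions in the rescaled $Q^-$ as $x=\bar x+(t-\bar t)\bar v+y$, with $|y|<(r/40)^3$. Since $t<t'$ and $n(x')\cdot v'<0$,
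\[
n(x')\cdot(x-x')\ge n(x')\cdot y-2\theta r^3,\qquad|x-x'|^2\le Cr^4\jp{\bar v}^2\le Ccr^3 .
\]
As $\partial\Omega$ is $C^2$, we get $x\notin\Omega$ whenever $n(x')\cdot y>(2\theta+Cc)r^3$. For small $\theta$ and $c$, this holds on a quarter of the set. The claim is proved.

Iterating \eqref{osc} gives $\omega(r)\le C(r\jp{\bar v}^2)^{\alpha_1}$ for some $\alpha_1>0$ and all $r>0$. If $t\le\bar t$ and $0<|z-\bar z|\le1$, then $z\in Q_r(\bar z)$ with $r=2(|z-\bar z|\jp{\bar v})^{1/3}$. Interpolation with the exponential decay of $f$ gives both estimates. In the interior, only the first case is needed.
\end{proof}

\begin{lemma}\label{l:grad}
Let $f$ be the solution in Lemma~\ref{l:lin}. If $(a,\mu,w)$ are locally H\"older continuous, then $Yf$, $\nabla_vf$ and $\nabla_v^2f$ are continuous in $\cO_T$. If the coefficients and the data are H\"older continuous up to the boundary, then for every $k$
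\[
\int_{\R^d}\jp v^k|\nabla_vf|^2\dd v\le C_k\min\{t,\delta(x)\}^{\alpha-1}.
\]
\end{lemma}

\begin{proof}
Consider a classical solution of $Yh=a\Delta_vh+b\cdot\nabla_vh+c_0h+G$ in $Q_1$, with H\"older coefficients and $a$ bounded below. The Schauder estimate \cite[Theorem 3.9]{IM} bounds H\"older norms of $Yh,\nabla_vh,\nabla_v^2h$ in $Q_{1/2}$ by $C(\|h\|_\infty+\|G\|_{C^{\alpha'}})$, for any sufficiently small $\alpha'>0$.

Mollify $(a,\mu,w)$. The corresponding solutions are smooth in $\cO_T$ by H\"ormander's theorem \cite{H}. They obey uniform local Schauder estimates and converge to $f$ by Lemma~\ref{l:lin}(iii). This proves the first assertion.

For the second, take $r=c\min\{\bar t,\delta(\bar x)\}^{1/2}/\jp{\bar v}$, so that $Q_r(\bar z)\subset\cO_T$. After rescaling to $Q_1$, the coefficients have H\"older norms bounded independently of $\bar z$. Apply the Schauder estimate to $f-f(\bar z)$ and use Lemma~\ref{l:hol}:
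\[
r|\nabla_vf(\bar z)|\le C\Big(\osc_{Q_r(\bar z)}f+r^2f(\bar z)\Big)\le C_jr^\alpha\jp{\bar v}^{-j}\quad\text{for every }j .
\]
Squaring and integrating in $\bar v$ gives the result.
\end{proof}

\end{document}
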